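\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\LevelVoronoi}{\textsc{LevelVoronoi}\xspace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vor}{\mathrm{Vor}}
\newcommand{\del}{\mathrm{Del}}
\newcommand{\ball}{\mathrm{ball}}
\newcommand{\lk}{\mathrm{lk}}

\title{Voronoi Diagrams and Delaunay Triangulations\\ in Logarithmic Time per Face}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that the Voronoi diagram of $n$ points in general position in any fixed dimension can be computed deterministically in $O(f\log n)$ time and $O(f)$ space, where $f$ is its number of faces.
  This removes the factor $\log\Delta$ from the $O(f\log n\log\Delta)$ bound of Miller and Sheehy, in which $\Delta$ is the spread of the points.
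  It also improves the bounds $O(f\log^2 n)$ for $\R^3$ and $O(f\log^3 n)$ for $\R^4$.
  Like Miller and Sheehy, we add extra points and later take them out.
  We take them out in $O(\log n)$ rounds, chosen so that each round changes only $O(f)$ simplices whatever the spread.
  Each removal is a lazy sweep that spends logarithmic time on simplices of the final output and constant time on all others.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

  The Voronoi diagram of $n$ points in $\R^d$, or equivalently their Delaunay triangulation, can be built in $O(n\log n+n^{\lceil d/2\rceil})$ time~\cite{chazelle93}.
  This is optimal in the worst case, but the number of faces $f$ of a particular diagram may be as small as $\Theta(n)$.
  One would like an \emph{output-sensitive} algorithm whose running time is close to $f$ on every input.
  Throughout, $d\ge2$ is fixed and hidden constants may depend on it.

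  The classical approach treats the diagram as a convex hull in $\R^{d+1}$.
  Seidel's shelling algorithm takes $O(n^2+f\log n)$ time~\cite{seidel86}, and Matou\v{s}ek and Schwarzkopf lowered the first term to roughly $n^{2-2/(\lceil d/2\rceil+1)}$~\cite{matousek92}.
  Further tradeoffs between $n$ and $f$ are due to Chan~\cite{chan96} and to Chan, Snoeyink, and Yap~\cite{chan97}.
  The latter paper achieves $O(f\log^2n)$ for diagrams in $\R^3$, and Amato and Ramos achieve $O(f\log^3n)$ in $\R^4$~\cite{amato96}.
  For $d\ge5$ and $f$ close to $n$, all of these bounds exceed $f$ by a polynomial factor.

  Miller and Sheehy found a different route~\cite{miller14}.
  They add Steiner points until the diagram is sparse, and then remove them by a sequence of flips ordered in a heap.
  Their running time is $O(f\log n\log\Delta)$ in every fixed dimension, where the spread $\Delta$ is the diameter of the input divided by the distance between its closest pair.
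  The factor $\log\Delta$ counts the flips per face, and the factor $\log n$ pays for the heap.
  Since $\Delta=\Omega(n^{1/d})$, this bound is never better than $O(f\log^2n)$, and it loses a factor of $n$ when the spread is exponential.
  They ask whether $\log\Delta$ can be replaced by $\log n$, and whether the cost of the heap can be reduced.
  In this paper we do both.

  \paragraph{Contribution}

    We give a deterministic algorithm, \LevelVoronoi, that runs in $O(f\log n)$ time and $O(f)$ space (Theorem~\ref{thm:main}).
    It uses the general position assumption of~\cite{miller14} and no assumption about the spread or the precision of the coordinates.
    The table compares it with the near-linear bounds known to us.
    \begin{center}
      \begin{tabular}{lll}
        \hline
        Dimension & Previous bound & This paper\\
        \hline
        $d=3$ & $O(f\log^2n)$ \cite{chan97} & $O(f\log n)$\\
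        $d=4$ & $O(f\log^3n)$ \cite{amato96} & $O(f\log n)$\\
        any fixed $d$ & $O(f\log n\log\Delta)$ \cite{miller14} & $O(f\log n)$\\
        \hline
      \end{tabular}
    \end{center}
    To our knowledge, no bound of the form $f\log^{O(1)}n$ was known for $d\ge5$ without a restriction on the spread.
    The new bound is optimal in the algebraic computation tree model when $f=O(n)$, because the diagram of collinear points sorts them.

    There are two new ingredients.
    The first is a nested sequence of $O(\log n)$ Steiner sets in which the empty balls of one set that contain any given point together reach only $O(1)$ points of the preceding set.
    Removing the Steiner points one level at a time then destroys $O(f\log n)$ simplices in total.
    The second is a way to remove a Steiner point that has $O(1)$ Steiner neighbors.
    It takes $O(k+m\log n)$ time, where $k$ simplices are destroyed and $m$ simplices \emph{spanned by input points} are created.
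    Simplices of the latter kind are never destroyed, so the logarithm is paid only $f$ times.

  \paragraph{Related Work}

    The plan of reaching the output from a sparse superset belongs to Miller and Sheehy~\cite{miller14}; Sheehy later applied it to weighted $\alpha$-complexes~\cite{sheehy15}.
    Bern, Eppstein, and Gilbert showed that $O(n)$ Steiner points suffice to make a Delaunay triangulation linear in size~\cite{bern94}.
    Their construction and the hierarchical meshes of Miller, Phillips, and Sheehy~\cite{miller11} hide a tight cluster behind a constant number of points, as we do.
    Our first triangulation is found by descending a hierarchy, in the manner of Kirkpatrick~\cite{kirkpatrick83} and Devillers~\cite{devillers02}.

    The sweep underlying our removal step is Seidel's shelling~\cite{seidel86}, which Devillers adapted to vertex deletion in the space of spheres~\cite{devillers99}.
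    In those algorithms every new simplex passes through the priority queue.
    Buchin et al.\ give a randomized deletion method for $\R^3$, whose cost is measured by an incremental construction on the neighbors and not by the output~\cite{buchin13}.
    Our way of postponing work is in the spirit of deferred data structuring~\cite{karp88}.
    A bound of the same shape as our removal cost was obtained by Cabello, Chan, and Giannopoulos, by other methods, for correcting a planar triangulation with few non-Delaunay edges~\cite{cabello26}.

\section{Background}
\label{sec:background}

  \paragraph{Points and the Model of Computation}

    The input is a set $P\subset\R^d$ of $n\ge2$ points.
    We write $\ball(c,r)$ for a closed Euclidean ball, and abbreviate $X\cup\{y\}$ and $X\setminus\{y\}$ to $X+y$ and $X-y$.
    A set is in \textbf{general position} if each of its cospherical subsets is affinely independent.
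    This is a restatement of the condition in~\cite{miller14}, and we assume it of $P$.

    We work on a real RAM with the four arithmetic operations and comparisons; no floor function is needed.
    We use two standard planar subroutines.
    A linear program in two variables can be solved in deterministic linear time~\cite{megiddo83}.
    A convex polygon with at most $N$ edges, stored in a balanced tree, can be cut by a halfplane or searched for an extreme vertex in $O(\log N)$ amortized time~\cite{preparata85}.

  \paragraph{Voronoi Diagrams and the Space of Spheres}

    For $y\in\R^d$ and $\xi=(c,a)\in\R^d\times\R$, let
    \[
      \pi_y(\xi):=\|y\|^2-2\langle c,y\rangle+a .
    \]
    This is the power of $y$ with respect to the sphere with center $c$ and squared radius $\|c\|^2-a$, and we identify $\xi$ with that sphere.
    The point $y$ is \textbf{tight} at $\xi$ if $\pi_y(\xi)=0$.
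    The sphere $o_y:=(y,\|y\|^2)$ of radius zero satisfies $\pi_x(o_y)=\|x-y\|^2$.
    Each $\pi_y$ is an affine function of $\xi$, and the gradients of several of them are linearly independent exactly when the points are affinely independent.
    For finite sets $X$ and $U$, define
    \[
      E(X):=\{\xi:\pi_y(\xi)\ge0\text{ for all }y\in X\},\qquad
      F_U:=\{\xi:\pi_y(\xi)=0\text{ for all }y\in U\}.
    \]
    For $X$ in general position, the \textbf{Delaunay triangulation} $\del_X$ is the simplicial complex of nonempty sets $\sigma\subseteq X$ with $E(X)\cap F_\sigma\ne\emptyset$.
    The centers of the spheres in $E(X)\cap F_\sigma$ form the face of the \textbf{Voronoi diagram} $\vor_X$ dual to $\sigma$.
    Thus $f=|\del_P|\ge n$, and it is enough to compute $\del_P$.

    We often use the following \textbf{exit principle}.
    If a segment starts in a polyhedron and ends outside it, then at the last point of the segment in the polyhedron, equality holds in some constraint that the far endpoint violates.
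    In particular, a nonempty polyhedron does not change if we drop constraints that are tight nowhere on it.

  \paragraph{Split Trees}

    The \textbf{split tree} of a finite set $Y$ is the binary tree obtained by bisecting the longest side of the bounding box of $Y$ and recursing on the two subsets until single points remain.
    Callahan and Kosaraju showed how to build it in $O(|Y|\log|Y|)$ time~\cite{callahan95}.
    We count a node among its own ancestors, and also as lying below itself.
    Let $Y_u$ be the set of points below a node $u$.
    The \textbf{representative} of $u$ is its leftmost leaf.
    The \textbf{size} $r_u$ is $d$ times the longest side of the bounding box of $Y_u$.
    So $r_u$ bounds the diameter of $Y_u$, does not increase down the tree, and is zero exactly at the leaves.
    For $r>0$, a node is \textbf{$r$-maximal} if it has size less than $r$ and none of its proper ancestors does.

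    Split trees have a standard \textbf{packing property}: for any constant $C$, a ball of radius $Cr$ meets $Y_u$ for only $O(1)$ $r$-maximal nodes $u$.
    To see this, cut a cube containing $Y$ by the splitting hyperplanes, giving each node a box that contains its points.
    By induction, all sides of the box of a child of $v$ have length at least $r_v/2d$.
    So, unless the root is $r$-maximal, the boxes of the $r$-maximal nodes have disjoint interiors and sides at least $r/2d$, and the claim follows by comparing volumes.

\section{Algorithm}
\label{sec:algorithm}

  \LevelVoronoi first constructs point sets
  \[
    M=M_0\supseteq M_1\supseteq\dots\supseteq M_L=\Gamma,\qquad |M|=O(n),\quad L=O(\log n),
  \]
  and computes $\del_M$.
  Here $M$ contains $P$, the set $M_1=M\setminus P$ consists of the \textbf{Steiner points}, and the \textbf{frame} $\Gamma$ is the vertex set of a large enclosing simplex.
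  Then, in \textbf{round} $j=1,\dots,L-1$, it removes the points of $M_j\setminus M_{j+1}$ one at a time, in any order.
  Last, it discards the frame.
  The current triangulation is stored as a list of $d$-simplices with adjacency pointers and one incident simplex for each vertex.

  \subsection{Preprocessing}
  \label{sub:preprocessing}

    \paragraph{Patches}
    Let $T$ be the split tree of $P$, and let $p_u$ be the representative of its node $u$.
    For each internal node, form the constant-size set
    \[
      \Lambda_u:=\Bigl(p_u+\frac{r_u}{2d}\,\Z^d\Bigr)\cap\ball\Bigl(p_u,\frac{21}{4}r_u\Bigr).
    \]
    Lattice points of many different scales might crowd together, so we snap them.
    Build a second split tree $T'$ on the union of the sets $\Lambda_u$.
    The \textbf{patch} $S_u$ is obtained by replacing each point of $\Lambda_u$ with the representative of its $(r_u/4)$-maximal ancestor in $T'$.
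    The patch of a leaf $u$ of $T$ is $S_u:=\{p_u\}$.

    \paragraph{The frame and the perturbation}
    Let $\Gamma$ be the vertex set of a fixed simplex with the origin in its interior, scaled by a large factor $\omega$.
    The Steiner points are the points of $\Gamma$ and of the patches of internal nodes.
    A point shared by several such patches is a single Steiner point.
    Number the coordinates of all Steiner points and add $\varepsilon_i$ to the $i$th one.
    The input points are not moved.

    The parameters are symbolic, with $1\gg1/\omega\gg\varepsilon_1\gg\varepsilon_2\gg\cdots>0$, as in~\cite{edelsbrunner90}.
    Every later geometric test asks for the sign of a polynomial of bounded degree in the coordinates of $O(1)$ points, and the dominant term gives the answer in constant time.
    There are finitely many such polynomials.
    Hence the same signs are realized by real values, with $\omega$ as large and the $\varepsilon_i$ as small as we please, and the analysis fixes such values.

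    \paragraph{Levels}
    A set of nodes of $T$ is \textbf{closed} if it contains the lowest common ancestor of any two of its members.
    A nonempty closed set is itself a tree, in which the parent of a node is its nearest proper ancestor in the set.
    Let $T_0$ be the set of all nodes and $T_1$ the set of internal nodes.
    For $j\ge1$, traverse the tree $T_j$ from the bottom up, giving each node a weight of one plus the weights of its children.
    If that weight is at least $4$, mark the node and reset its weight to $0$.
    Let $T_{j+1}$ consist of the marked nodes and their lowest common ancestors.

    At most a quarter of the nodes are marked, and adding common ancestors at most doubles their number.
    So $|T_{j+1}|\le|T_j|/2$, and $T_L=\emptyset$ for some $L=O(\log n)$.
    By construction, for all $0\le j<L$,
    \begin{equation}\label{eq:pieces}
      \text{each connected subset of the tree $T_j$ that avoids $T_{j+1}$ has at most $3$ nodes.}
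    \end{equation}
    The levels are
    \[
      M_j:=\Gamma\cup\bigcup_{u\in T_j}S_u .
    \]
    We compute $\del_M$ by finding the neighbors of each point in $M_L,M_{L-1},\dots,M_0$ in turn.
    The details are in Lemma~\ref{lem:preprocessing}.

  \subsection{Sweeping out a Steiner point}
  \label{sub:sweep}

    Let $X$ be the current point set and $s\in X\setminus(P\cup\Gamma)$ the point to be removed.
    Let $A$ be the set of input points adjacent to $s$ in $\del_X$.
    Let $B$ consist of $\Gamma$ and the Steiner points adjacent to $s$.
    The \textbf{height} of a sphere is $g(\xi):=-\pi_s(\xi)$.
    Define
    \[
      W:=E(B)\cap\{g\ge0\},\qquad Q:=W\cap E(A),\qquad Q_U:=Q\cap F_U .
    \]
    We will see that $|B|=O(1)$, and that the vertices of $Q$ of positive height give the new $d$-simplices.

    The sweep keeps track of simplices spanned by input points only.
    It grows a complex $K$ from $K_0$ to $K_\star$, where
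    \[
      K_0:=\{\sigma\subseteq A:\sigma+s\in\del_X\},\qquad
      K_\star:=\{\sigma\subseteq A:Q_\sigma\ne\emptyset\}.
    \]
    These complexes include the empty set.
    For $\sigma\in K$, let $\lk_K(\sigma):=\{p\in A\setminus\sigma:\sigma+p\in K\}$ be its \textbf{link}.
    For $U=\sigma\cup\tau$ with $\sigma\in K$ and $\tau\subseteq B$, let
    \[
      Q^K_U:=W\cap F_U\cap E(\lk_K(\sigma)).
    \]
    This is the superset of $Q_U$ cut out by the constraints known so far.

    If $|U|=d-1$, we call $U$ a \textbf{plate}; then $Q_U^K$ is a convex polygon or is empty.
    The highest point $\xi$ of a nonempty $Q_U^K$ is the \textbf{top} of the plate.
    It is unique, and the points tight at $\xi$ are those of $U$ and the two that define $\xi$ as a vertex of the polygon (Lemma~\ref{lem:cap}).
    The input points among them form the \textbf{label} of $\xi$.
    A top is a \textbf{candidate} if its label is not in $K$.
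    The removal has three steps.
    \begin{enumerate}
      \item Read $K_0$ from the simplices incident to $s$, and set $K:=K_0$.
      \item While there is a candidate, choose one of least height, and add its label and all subsets of its label to $K$.
      \item List the sets $V=\sigma\cup\tau$ with $\sigma\in K$, $\tau\subseteq B$, $|V|=d+1$, and $Q_V^K\ne\emptyset$.
        Replace the $d$-simplices incident to $s$ with these sets.
    \end{enumerate}

  \subsection{Maintaining the tops}
  \label{sub:tops}

    Constructing all the polygons $Q_U^{K_0}$ by sorting their edges would cost an extra logarithmic factor.
    Instead, each plate $U=\sigma\cup\tau$ divides $\lk_K(\sigma)$ into \textbf{active} and \textbf{dormant} points.
    It stores only the polygon $\Pi_U\supseteq Q_U^K$ cut from $W\cap F_U$ by the constraints of the active points.

    Suppose $\sigma\in K_0$.
    At the start, we find the top of $Q_U^{K_0}$ by linear programming, and discard the plate for good if this polygon is empty.
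    The at most two points of $\lk_{K_0}(\sigma)$ that are tight at the top become active.
    Every other $p\in\lk_{K_0}(\sigma)$ is dormant, and is placed in a max-heap belonging to $U$ with the fixed \textbf{key}
    \[
      \kappa(U+p):=\max\{g(\xi):\xi\in Q^{K_0}_{U+p}\},
    \]
    where $\max\emptyset=-\infty$.
    Note that the key is a linear program in one variable, with constraints taken from $W$ and the link of $\sigma+p$.

    Any point that joins a link during the sweep is activated at once.
    In particular, plates created during the sweep have no dormant points.
    Initially, and after its link changes, we \textbf{settle} a plate as follows:
    \begin{quote}
      While $\Pi_U$ is nonempty and the largest dormant key is at least the maximum height on $\Pi_U$, activate the point with that key.
    \end{quote}
    We then report the highest point of $\Pi_U$, if there is one, as the top of $U$.

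    The candidates are kept in a min-heap ordered by height.
    Suppose Step~2 adds a label $\rho$.
    A plate $\sigma\cup\tau$ is affected only if it is new, or the link of $\sigma$ grows, or the label of its top enters $K$.
    In each case $\sigma\subseteq\rho$, so only these plates are updated.

  \subsection{Postprocessing}

    After the last round we hold $\del_{P\cup\Gamma}$.
    We output its simplices, of all dimensions, that have no vertex in $\Gamma$.

\section{Analysis}
\label{sec:analysis}

\subsection{Boundary and Degeneracy Issues}

  Since $\omega$ is large, all points of $M\setminus\Gamma$ lie in the interior of the frame simplex.
  The frame also does not disturb the output.

  \begin{lemma}[Frame]\label{lem:frame}
    The simplices of $\del_{P\cup\Gamma}$ contained in $P$ are exactly those of $\del_P$.
  \end{lemma}
  \begin{proof}
    One inclusion holds because $E(P\cup\Gamma)\subseteq E(P)$.
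    For the other, fix one sphere in $E(P)\cap F_\sigma$ for each $\sigma\in\del_P$.
    For large $\omega$, the points of $\Gamma$ lie outside these finitely many spheres.
  \end{proof}

  \begin{lemma}[Genericity]\label{lem:generic}
    The following hold, where $s$ is any Steiner point.
    \begin{enumerate}
      \item[(G1)] $M$ is in general position.
      \item[(G2)] $s$ is not in the affine hull of $d$ or fewer other points of $M$.
      \item[(G3)] If $\xi\ne\xi'$ are spheres, each through $d+1$ points of $M-s$, then $\pi_s(\xi)\ne\pi_s(\xi')$.
    \end{enumerate}
  \end{lemma}
  \begin{proof}
    A polynomial in the Steiner coordinates that is not identically zero is nonzero after the symbolic perturbation.
    A violation of any of the conditions is one of finitely many polynomial equations, so it suffices to show that the equation could be broken by moving one Steiner point.
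    For (G2), move $s$ off the affine hull.
    For (G1), take a minimal affinely dependent cospherical set.
    It contains a Steiner point because $P$ is in general position, so it has $d+2$ points by (G2).
    Move that Steiner point off the sphere determined by the other $d+1$.
    For (G3), the difference $\pi_s(\xi)-\pi_s(\xi')$ is an affine function of $s$ that is not identically zero.
  \end{proof}

\subsection{Correctness of a removal}

  We fix one removal and use the notation of Sections~\ref{sub:sweep} and~\ref{sub:tops}.

  \begin{lemma}[Cap]\label{lem:cap}
    \leavevmode
    \begin{enumerate}
      \item[(a)] $Q=E(X-s)\cap\{g\ge0\}$.
        The $d$-simplices of $\del_{X-s}$ are those of $\del_X$ that avoid $s$, together with the sets $V\subseteq A\cup B$ with $|V|=d+1$ and $Q_V\ne\emptyset$.
      \item[(b)] Let $R=W\cap F_U\cap E(A')$ be nonempty, where $U\subseteq A\cup B$ and $A'\subseteq A$.
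        The maximum of $g$ on $R$ is positive and is attained at a unique point.
        If the minimum is positive, it too is attained at a unique point.
        At such a point, exactly $d+1$ points of $M$ are tight, and they lie in $U\cup B\cup A'$.
    \end{enumerate}
  \end{lemma}
  \begin{proof}
    (a) The polyhedron $Q':=E(X-s)\cap\{g\ge0\}$ contains $o_s$.
    Suppose $y\in X-s$ is tight at $\zeta\in Q'$.
    The segment from $\zeta$ to $o_y$ lies in $E(X-s)\cap F_{\{y\}}$ and ends at a negative height.
    Its point of height zero shows that $\{y,s\}\in\del_X$, so $y\in A\cup B$.
    Hence the constraints of points outside $A\cup B$ can be dropped, and $Q'=Q$.
    By (G1), the circumsphere of a $d$-simplex of $\del_{X-s}$ has nonzero height.
    The height is negative exactly when the simplex is in $\del_X$, and positive exactly when the sphere is in $Q$.

    (b) If $(c,a)$ is a recession direction of $W$, then the affine function $y\mapsto a-2\langle c,y\rangle$ is nonnegative on $\Gamma$ and nonpositive at $s$.
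    As $s$ is interior to the frame simplex, this function is zero.
    So $W$ and $R$ are bounded.
    At a point of $R$ of height zero, the tight points, including $s$, have independent gradients by (G1).
    We can therefore increase $g$ while the other tight points stay tight, so the maximum is positive.
    An edge of $R$ on which $g>0$ lies on a line $F_V$ with $|V|=d$ and $s\notin V$, and $g$ is not constant on this line by (G2).
    So a positive extremum is attained at a single vertex.
    That vertex is determined by $d+1$ points of $U\cup B\cup A'$, and (G1) allows no further tight point.
  \end{proof}

  The next lemma says that $Q_\sigma^K$ can be too large only when a simplex containing $\sigma$ is missing from $K$.

  \begin{lemma}[Missing Simplex]\label{lem:missing}
    Let $K_0\subseteq K\subseteq K_\star$ be a complex, and let $\sigma\in K$.
    If $\eta\in Q_\sigma$ and $\xi\in Q_\sigma^K\setminus Q$, then the segment $\eta\xi$ meets $Q_{\sigma+p}$ for some $p\in A$ with $\sigma+p\notin K$.
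    Consequently, if $\lk_K(\sigma)=\lk_{K_\star}(\sigma)$, then $Q^K_{\sigma\cup\tau}=Q_{\sigma\cup\tau}$ for all $\tau\subseteq B$.
  \end{lemma}
  \begin{proof}
    The segment lies in $W\cap F_\sigma$.
    By the exit principle, some $p\in A$ with $\pi_p(\xi)<0$ is tight at its last point in $Q$.
    Since $\xi\in Q_\sigma^K$, this $p$ is in neither $\sigma$ nor $\lk_K(\sigma)$.
    It is in $\lk_{K_\star}(\sigma)$.
    As $Q_\sigma\ne\emptyset$, equality of the links therefore forces $Q_\sigma^K=Q_\sigma$, and we intersect both sides with $F_\tau$.
  \end{proof}

  The \textbf{birth height} of $\sigma\in K_\star$ is $b(\sigma):=\min\{g(\xi):\xi\in Q_\sigma\}$.
  By Lemma~\ref{lem:cap}(a), $K_0$ is the set of simplices of birth height zero.
  It includes every vertex of $A$.
  For this reason the sweep does not need the linear programs that account for the quadratic term in Seidel's algorithm.

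  \begin{lemma}[Sweep]\label{lem:sweep}
    Step~2 adds the simplices of $K_\star\setminus K_0$ in order of birth height and stops with $K=K_\star$.
    Step~3 then produces $\del_{X-s}$.
  \end{lemma}
  \begin{proof}
    Suppose inductively that $K=\{\sigma\in K_\star:b(\sigma)\le t\}$ for some $t\ge0$.
    Let $t'>t$ be the least birth height in $K_\star\setminus K$, or $\infty$ if $K=K_\star$.

    We first show that every candidate $\xi$ has height at least $t'$, so that there are none if $K=K_\star$.
    Let $\xi$ be the top of the plate $\sigma\cup\tau$.
    If $\xi\in Q$, its label is in $K_\star\setminus K$ and is born at height at most $g(\xi)$, as required.
    Otherwise, apply Lemma~\ref{lem:missing} with $\eta$ a lowest point of $Q_\sigma$.
    The segment $\eta\xi$ starts at height at most $t$ and contains a point of height at least $t'$.
    Since $g$ is affine, $g(\xi)\ge t'$.

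    Next we show that if $t'<\infty$, there is a candidate of height $t'$.
    Take $\rho\in K_\star$ with $b(\rho)=t'$.
    Let $\nu$ be the lowest point of $Q_\rho$, and let $V\subseteq A\cup B$ be the $d+1$ points tight at $\nu$.
    Since $V\cap A$ contains $\rho$, it is not in $K$.
    Write $s=\sum_{y\in V}\lambda_yy$ with $\sum_{y\in V}\lambda_y=1$.
    The function $\pi_s-\sum_y\lambda_y\pi_y$ is constant, and evaluating it at $\nu$ gives
    \begin{equation}\label{eq:height}
      g(\xi)=t'-\sum_{y\in V}\lambda_y\,\pi_y(\xi)\qquad\text{for all }\xi.
    \end{equation}
    Let $V^+:=\{y\in V:\lambda_y>0\}$, which is nonempty.
    For $y\in V^+$, move slightly from $\nu$ along the line $F_{V-y}$ so that $\pi_y$ increases.
    The point stays in $Q$, and its height drops below $t'$.
    Therefore $(V\cap A)-y\in K$, which also shows that $y\in A$.

    If $V^+$ were a single point $p$, then~\eqref{eq:height} would give $g\ge t'$ on $Q_{\{p\}}$, contrary to $b(\{p\})=0$.
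    So we can choose distinct $p,q\in V^+$.
    Put $U:=V\setminus\{p,q\}$ and $\sigma:=U\cap A$.
    We have just seen that $\sigma+p$ and $\sigma+q$ are in $K$.
    Hence $U$ is a plate, and both $\pi_p$ and $\pi_q$ are nonnegative on $Q_U^K$.
    By~\eqref{eq:height}, $g\le t'$ on $Q_U^K$.
    As $\nu\in Q_U\subseteq Q_U^K$, the top of $U$ is $\nu$.
    Its label is $V\cap A\notin K$, so it is a candidate.

    By (G3), every candidate of height $t'$ equals $\nu$, so Step~2 adds the subsets of $V\cap A$.
    All of these have birth height at most $t'$.
    Conversely, if $b(\rho')=t'$, then the lowest point of $Q_{\rho'}$ is $\nu$, again by (G3), and so $\rho'\subseteq V\cap A$.
    This restores the inductive hypothesis with $t'$ in place of $t$.

    When $K=K_\star$, Lemma~\ref{lem:missing} gives $Q_V^K=Q_V$ for each set tested in Step~3.
    Every $V\subseteq A\cup B$ with $Q_V\ne\emptyset$ has $V\cap A\in K_\star$, so none is overlooked.
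    Now apply Lemma~\ref{lem:cap}(a).
  \end{proof}

  It remains to check that the dormant points can safely be ignored.

  \begin{lemma}[Settling]\label{lem:settling}
    After a plate $U$ is settled, either $\Pi_U$ and $Q_U^K$ are both empty, or they have the same highest point.
  \end{lemma}
  \begin{proof}
    Since $Q_U^K\subseteq\Pi_U$, we need only show that the highest point $\xi$ of a nonempty $\Pi_U$ satisfies the dormant constraints.
    Suppose it does not.
    Then $U=\sigma\cup\tau$ with $\sigma\in K_0$, and $\xi\notin Q_U^{K_0}$.
    Let $\xi_0$ be the highest point of $Q_U^{K_0}$.
    All constraints of $Q_U^{K_0}$ that are tight at $\xi_0$ are among those defining $\Pi_U$, so $g(\xi)\le g(\xi_0)$.

    Let $\zeta$ be the last point of the segment $\xi_0\xi$ in $Q_U^{K_0}$.
    Some $p\in\lk_{K_0}(\sigma)$ is tight at $\zeta$ and has $\pi_p(\xi)<0$, so it is dormant.
    Because $K_0$ is a complex, $\lk_{K_0}(\sigma+p)\subseteq\lk_{K_0}(\sigma)$, and hence $\zeta\in Q^{K_0}_{U+p}$.
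    Thus $\kappa(U+p)\ge g(\zeta)\ge g(\xi)$, and the plate was not settled.
  \end{proof}

\subsection{Running time analysis}

  \begin{theorem}[Running Time]\label{thm:main}
    Fix $d\ge2$, and let $P$ be a set of $n\ge2$ points in general position in $\R^d$ whose Voronoi diagram has $f$ faces.
    Then \LevelVoronoi computes $\vor_P$ and $\del_P$ deterministically in $O(f\log n)$ time and $O(f)$ space.
  \end{theorem}

  We first study the geometry of the levels, then count the simplices that are destroyed, and finally bound the cost of one removal.
  The only facts we need about the patches are these.

  \begin{lemma}[Packing]\label{lem:packing}
    \leavevmode
    \begin{enumerate}
      \item[(a)] For every node $u$ of $T$, $S_u\subseteq\ball(p_u,6r_u)$.
      \item[(b)] If $u$ is internal, each point of $\ball(p_u,5r_u)$ is at distance less than $r_u$ from $S_u$.
      \item[(c)] For any constant $C$ and any $r>0$, a ball of radius $Cr$ contains $O(1)$ points of $\bigcup_{u:\,r_u\ge r}S_u$.
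    \end{enumerate}
  \end{lemma}
  \begin{proof}
    Let $r_{\min}$ be the least size of an internal node of $T$.
    We may assume that the perturbation moves each point by less than $r_{\min}/4$.
    Snapping moves a point of $\Lambda_u$ by less than $r_u/4$, and every point of $\ball(p_u,5r_u)$ is within $r_u/4$ of $\Lambda_u$.
    This gives (a) and (b).

    For (c), we may assume $r\ge r_{\min}$, since raising $r$ to this value leaves the union unchanged.
    Consider a point of $S_u$ with $r_u\ge r$.
    Its unperturbed position $y$ is the leftmost leaf of an $(r_u/4)$-maximal node $v$ of $T'$.
    The $(r/4)$-maximal ancestor of $y$ lies on the path from $v$ to $y$, so $y$ is its representative as well.
    Distinct points of the union therefore belong to distinct $(r/4)$-maximal nodes of $T'$.
    Apply the packing property of $T'$ to the ball with its radius increased by $r/4$.
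  \end{proof}

  Say that $y\in\R^d$ is \textbf{$j$-visible} from $z\in\R^d$ if some closed ball containing both has no point of $M_j$ in its interior.
  The relation is symmetric, and $j$-visibility implies $(j+1)$-visibility.
  Consecutive levels may be separated by arbitrarily many distance scales.
  Even so, each level hides all but a few points of the one before it.

  \begin{lemma}[Visibility]\label{lem:visibility}
    For every $0\le j<L$ and every $z\in\R^d$, only $O(1)$ points of $M_j$ are $(j+1)$-visible from $z$.
  \end{lemma}
  \begin{proof}
    In this proof, visible means $(j+1)$-visible.
    The frame contributes at most $d+1$ points, so we count visible points in the patches $S_w$ with $w\in T_j$.

    Call a point $y$ \emph{near} a node $u\in T_{j+1}$ if $\|y-p_u\|\le4r_u$.
    Note that such a node is internal.
    We claim that
    \begin{equation}\label{eq:shield}
      \text{if $y$ is near $u$, then all points visible from $y$ lie in $\ball(y,2r_u)$.}
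    \end{equation}
    Indeed, a ball of radius at least $r_u$ that contains $y$ includes a ball of radius exactly $r_u$ that contains $y$.
    The center of the latter is in $\ball(p_u,5r_u)$, so its interior meets $S_u\subseteq M_{j+1}$ by Lemma~\ref{lem:packing}(b).

    Call a node $v$ of $T$ \emph{remote} if $z$ is not near any node of $T_{j+1}$ below $v$.
    We show that the nodes of $T_j$ below a remote node $v$ contribute $O(1)$ points visible from $z$.
    Since $T_j$ is closed, these nodes form a connected subset of the tree $T_j$.
    If none is in $T_{j+1}$, there are at most three of them by~\eqref{eq:pieces}, and each patch has constant size.
    Otherwise, since $T_{j+1}$ is closed, its nodes below $v$ all lie below one of them, say $u$.
    The nodes $w\in T_j$ below $v$ are then of three kinds.
    \begin{itemize}
      \item Those not below $u$ form a connected subset of $T_j$ that avoids $T_{j+1}$.
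        There are at most three.
      \item Those below $u$ with $r_w\le r_u/6$ have $S_w\subseteq\ball(p_u,2r_u)$ by Lemma~\ref{lem:packing}(a).
        Every point of this ball is near $u$ and is farther than $2r_u$ from $z$.
        By~\eqref{eq:shield}, none is visible from $z$.
      \item Those below $u$ with $r_w>r_u/6$ have $S_w\subseteq\ball(p_u,7r_u)$.
        Together they have $O(1)$ points by Lemma~\ref{lem:packing}(c).
    \end{itemize}

    If the root is remote, we are done.
    If not, let $r>0$ be the least size of a node of $T_{j+1}$ that $z$ is near.
    By~\eqref{eq:shield}, all points visible from $z$ lie in $\ball(z,2r)$.
    The nodes with $r_w\ge r$ contribute $O(1)$ of them by Lemma~\ref{lem:packing}(c).
    A node with $r_w<r$ lies below an $r$-maximal node $v$, which is remote by the choice of $r$.
    If $S_w$ has a visible point, then $p_w$ is an input point below $v$ within distance $8r$ of $z$.
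    By the packing property of $T$, only $O(1)$ nodes $v$ arise in this way, and each contributes $O(1)$ points.
  \end{proof}

  As a first consequence, the initial triangulation is cheap.

  \begin{lemma}[Preprocessing Bound]\label{lem:preprocessing}
    The levels and $\del_M$ can be computed in $O(n\log n)$ time and $O(n)$ space.
  \end{lemma}
  \begin{proof}
    The two split trees take $O(n\log n)$ time.
    To snap the lattice points, traverse $T'$ while keeping the path from the root in an array, and find each required ancestor by binary search on sizes.
    The trees $T_j$ take linear time in total.

    For $z\in M$, let $N_j(z)$ be the set of points of $M_j$ that are $j$-visible from $z$, and let
    \[
      C_j(z):=\{c\in\R^d:\|c-z\|\le\|c-y\|\text{ for all }y\in M_j\}.
    \]
    We have $|N_j(z)|=O(1)$, by Lemma~\ref{lem:visibility} if $j<L$ and trivially if $j=L$.
    A ball that contains two points includes a ball with both on its boundary.
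    So $N_j(z)$ consists of exactly those $y\in M_j$ whose inequality is tight somewhere on the nonempty polyhedron $C_j(z)$.
    Hence, given a constant-size subset of $M_j$ that contains $N_j(z)$, we can compute $C_j(z)$ and $N_j(z)$ in constant time.

    For $j=L$, the frame is such a subset.
    Suppose now that all the sets $N_{j+1}(z)$ are known.
    In $O(n)$ time, invert them to get
    \[
      I(y):=\{x\in M_j:y\in N_{j+1}(x)\}\qquad\text{for each }y\in M_{j+1}.
    \]
    Each $I(y)$ has constant size, by symmetry and Lemma~\ref{lem:visibility}.
    If $x\in N_j(z)$, enlarge a witnessing ball about its center until its boundary meets a point $y\in M_{j+1}$.
    Then $y\in N_{j+1}(z)$ and $x\in I(y)$.
    Thus $\bigcup_{y\in N_{j+1}(z)}I(y)$ is the subset we need, and each level takes $O(n)$ time.
    Only two levels are stored at once.

    Finally, $C_0(z)$ is the Voronoi cell of $z$ in $M$, and its vertices give the $d$-simplices of $\del_M$ incident to $z$.
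    Their facets are matched by radix sort.
  \end{proof}

  \paragraph{Counting Simplices}
    For the removal of $s$ from the current set $X$, let $k_s$ be the number of simplices of $\del_X$ that contain $s$, and let $m_s:=|K_\star\setminus K_0|$.
    We bound the totals of these two quantities separately, because only the second will be charged a logarithm.

  \begin{lemma}[Structural Change]\label{lem:change}
    Every intermediate triangulation has $O(f)$ simplices, and $|B|=O(1)$ in every removal.
    Moreover, $\sum_sk_s=O(f\log n)$ and $\sum_sm_s\le f$.
  \end{lemma}
  \begin{proof}
    Throughout round $j$, we have $P\cup M_{j+1}\subseteq X\subseteq P\cup M_j$.
    Write a simplex of $\del_X$ as $\sigma\cup\tau$ with $\sigma\subseteq P$ and $\tau\subseteq M_j$.
    It has a circumscribing ball with no point of $P$ or $M_{j+1}$ in its interior.
    So $\sigma$ is empty or belongs to $\del_P$, and all of $\tau$ is $(j+1)$-visible from each vertex of the simplex.

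    By Lemma~\ref{lem:visibility}, each $\sigma\in\del_P$ is paired with only $O(1)$ sets $\tau$ over the \emph{entire round}.
    Likewise, each Steiner point has $O(1)$ Steiner neighbors over the entire round.
    This gives $|B|=O(1)$ and leaves $O(n)$ simplices with $\sigma=\emptyset$.
    Thus $O(f+n)=O(f)$ distinct simplices ever appear in the round.
    A simplex counted in $k_s$ loses a vertex and cannot return, so the $k_s$ sum to $O(f)$ in each of the $O(\log n)$ rounds.

    Now let $\sigma\in K_\star\setminus K_0$.
    By Lemma~\ref{lem:cap}(a), the convex set $E(X-s)\cap F_\sigma$ has a point of positive height and none of height zero.
    So it has none of negative height either.
    Hence $\sigma$ is in $\del_{X-s}$ and not in $\del_X$.
    As $\sigma\subseteq P$, it survives all later removals and belongs to $\del_P$.
    Each simplex of $\del_P$ is therefore counted in at most one $m_s$.
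  \end{proof}

  The next lemma explains the choice of keys: settling can activate a point only if an associated link grows during the sweep.

  \begin{lemma}[Activation Bound]\label{lem:activation}
    During the removal of $s$, settling performs $O(m_s)$ activations over all plates.
  \end{lemma}
  \begin{proof}
    Call a simplex of $K_0$ \emph{incomplete} if its links in $K_0$ and $K_\star$ differ.
    It is then a facet of a simplex of $K_\star\setminus K_0$, so there are at most $(d+1)m_s$ incomplete simplices.

    Suppose settling activates $p$ in the plate $U=\sigma\cup\tau$.
    Let $\xi$ be the highest point of $\Pi_U$ just before this happens, and let $\zeta\in Q_{U+p}^{K_0}$ attain the key of $p$, so that $g(\zeta)\ge g(\xi)$.
    If $\sigma+p$ is not incomplete, then Lemma~\ref{lem:missing} gives
    \[
      \zeta\in Q_{U+p}\subseteq Q_U\subseteq\Pi_U .
    \]
    Then $\zeta=\xi$ by the uniqueness of the highest point, and $p$ is tight at $\xi$.
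    But by Lemma~\ref{lem:cap}(b), every point tight at $\xi$ is active or lies in $U\cup B$.
    So $\sigma+p$ must be incomplete.

    Since $|B|=O(1)$, each incomplete simplex arises from $O(1)$ pairs $(U,p)$, and each pair is activated at most once.
  \end{proof}

  \begin{lemma}[Removal Cost]\label{lem:removal}
    Removing $s$ takes $O(k_s+m_s\log n)$ time and $O(k_s+m_s)$ working space.
  \end{lemma}
  \begin{proof}
    Two facts are used repeatedly.
    There are $O(1)$ subsets $\tau\subseteq B$, and $\sum_{\sigma\in K}|\lk_K(\sigma)|\le(d+1)|K|$.

    \emph{Initialization.}
    Traverse the simplices incident to $s$ and number the points of $A\cup B$ consecutively.
    With these local numbers, radix sort produces $K_0$ in lexicographic order, with its links and incidences, in $O(k_s)$ time.
    A balanced search tree for $K$ is built from the sorted list in the same time.
    The initial top of a plate $\sigma\cup\tau$ costs $O(1+|\lk_{K_0}(\sigma)|)$.
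    A key $\kappa(U+p)$ costs $O(1+|\lk_{K_0}(\sigma+p)|)$, and each simplex plays the role of $\sigma+p$ only $O(1)$ times.
    So all tops and keys cost $O(k_s)$.
    Each $\Pi_U$ starts with constant size.
    The initial labels are tested for membership in $K_0$ by one more radix sort.
    The heaps of dormant points and the heap of candidates are built in linear time.

    \emph{The sweep.}
    Each iteration of Step~2 enlarges $K$, so there are at most $m_s$ iterations.
    An iteration inserts $O(1)$ simplices and link entries, and creates or updates $O(1)$ plates.
    Apart from the activations made by settling, this requires $O(1)$ operations on search trees, polygons, and heaps.
    Those activations require $O(m_s)$ further operations by Lemma~\ref{lem:activation}.
    Every structure has size polynomial in $n$, so the sweep costs $O(m_s\log n)$.

    \emph{The new simplices.}
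    Step~3 tests a set $\sigma\cup\tau$ by checking its circumsphere against $W$ and $\lk_{K_\star}(\sigma)$.
    All tests together cost $O(|K_\star|)=O(k_s+m_s)$.
    In the same time, a last radix sort matches the facets of the new simplices with each other and with the boundary of the hole left by $s$.

    All structures have total size $O(k_s+m_s)$.
  \end{proof}

  \paragraph{The main result.}
    The theorem now follows by adding up the three phases.

  \begin{proof}[Proof of Theorem~\ref{thm:main}]
    By Lemma~\ref{lem:preprocessing}, preprocessing yields $\del_M$ in $O(n\log n)$ time.
    By Lemmas~\ref{lem:sweep} and~\ref{lem:settling}, the rounds transform it into $\del_{P\cup\Gamma}$.
    By Lemmas~\ref{lem:change} and~\ref{lem:removal}, they take time
    \[
      O\Bigl(\sum_sk_s+\log n\sum_sm_s\Bigr)=O(f\log n).
    \]
    The last triangulation has $O(f)$ simplices.
    By Lemma~\ref{lem:frame}, we obtain $\del_P$ from it by listing the faces that avoid $\Gamma$.
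    Radix sort finds their incidences, and hence the dual diagram $\vor_P$, in $O(f)$ time.
    Since $n\le f$, the total time is $O(f\log n)$.
    At any moment we store the levels, one triangulation, and the working structures of one removal, so the space is $O(f)$.
  \end{proof}

\section{Conclusion}
\label{sec:conclusion}

  Steiner points give Voronoi diagrams at logarithmic cost per face in every fixed dimension.
  The spread disappears because the points are removed according to a balanced decomposition of a split tree and not according to scale.
  A second logarithm is avoided because the temporary simplices never have to be put in order.

  Several questions remain.
  We do not know whether $O(n\log n+f)$ time is possible, since our sweep still orders the output simplices by birth height.
  We have not treated degenerate inputs, for which a perturbation of $P$ can greatly increase the number of faces.
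  Finally, the method does not give a near-linear algorithm for general convex hulls.
  It depends on packing in Euclidean space, and on the fact that every input point lies in its own cell from the start.

\begin{thebibliography}{99}

\bibitem{amato96}
N.~M. Amato and E.~A. Ramos.
On computing Voronoi diagrams by divide-prune-and-conquer.
In \emph{Proc. 12th Symposium on Computational Geometry}, 1996.

\bibitem{bern94}
M.~Bern, D.~Eppstein, and J.~Gilbert.
Provably good mesh generation.
\emph{J. Comput. Syst. Sci.}, 48(3), 1994.

\bibitem{buchin13}
K.~Buchin, O.~Devillers, W.~Mulzer, O.~Schrijvers, and J.~Shewchuk.
Vertex deletion for 3D Delaunay triangulations.
In \emph{Proc. 21st European Symposium on Algorithms}, 2013.

\bibitem{cabello26}
S.~Cabello, T.~M. Chan, and P.~Giannopoulos.
Delaunay triangulations with predictions.
In \emph{Proc. Innovations in Theoretical Computer Science}, 2026. arXiv:2601.08106.

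\bibitem{callahan95}
P.~B. Callahan and S.~R. Kosaraju.
A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields.
\emph{J. ACM}, 42(1), 1995.

\bibitem{chan96}
T.~M. Chan.
Output-sensitive results on convex hulls, extreme points, and related problems.
\emph{Discrete Comput. Geom.}, 16, 1996.

\bibitem{chan97}
T.~M. Chan, J.~Snoeyink, and C.-K. Yap.
Primal dividing and dual pruning: Output-sensitive construction of four-dimensional polytopes and three-dimensional Voronoi diagrams.
\emph{Discrete Comput. Geom.}, 18, 1997.

\bibitem{chazelle93}
B.~Chazelle.
An optimal convex hull algorithm in any fixed dimension.
\emph{Discrete Comput. Geom.}, 10, 1993.

\bibitem{devillers99}
O.~Devillers.
On deletion in Delaunay triangulation.
In \emph{Proc. 15th Symposium on Computational Geometry}, 1999. arXiv:cs/9907023.

\bibitem{devillers02}
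O.~Devillers.
The Delaunay hierarchy.
\emph{Int. J. Found. Comput. Sci.}, 13(2), 2002.

\bibitem{edelsbrunner90}
H.~Edelsbrunner and E.~P. M\"ucke.
Simulation of simplicity: A technique to cope with degenerate cases in geometric algorithms.
\emph{ACM Trans. Graph.}, 9(1), 1990.

\bibitem{karp88}
R.~M. Karp, R.~Motwani, and P.~Raghavan.
Deferred data structuring.
\emph{SIAM J. Comput.}, 17(5), 1988.

\bibitem{kirkpatrick83}
D.~Kirkpatrick.
Optimal search in planar subdivisions.
\emph{SIAM J. Comput.}, 12(1), 1983.

\bibitem{matousek92}
J.~Matou\v{s}ek and O.~Schwarzkopf.
Linear optimization queries.
In \emph{Proc. 8th Symposium on Computational Geometry}, 1992.

\bibitem{megiddo83}
N.~Megiddo.
Linear-time algorithms for linear programming in $\R^3$ and related problems.
\emph{SIAM J. Comput.}, 12(4), 1983.

\bibitem{miller11}
G.~L. Miller, T.~Phillips, and D.~R. Sheehy.
Beating the spread: Time-optimal point meshing.
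In \emph{Proc. Symposium on Computational Geometry}, 2011.

\bibitem{miller14}
G.~L. Miller and D.~R. Sheehy.
A new approach to output-sensitive construction of Voronoi diagrams and Delaunay triangulations.
\emph{Discrete Comput. Geom.}, 52(3):476--491, 2014. Preliminary version: arXiv:1212.5098.

\bibitem{preparata85}
F.~P. Preparata and M.~I. Shamos.
\emph{Computational Geometry: An Introduction}.
Springer, 1985.

\bibitem{seidel86}
R.~Seidel.
Constructing higher-dimensional convex hulls at logarithmic cost per face.
In \emph{Proc. 18th ACM Symposium on Theory of Computing}, 1986.

\bibitem{sheehy15}
D.~R. Sheehy.
An output-sensitive algorithm for computing weighted $\alpha$-complexes.
In \emph{Proc. Canadian Conference on Computational Geometry}, 2015.

\end{thebibliography}

\end{document}
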